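\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\val}{{\rm val}}
\newcommand{\vac}{{\bf 1}}

\begin{document}
\title[Screening operators and Nichols algebras]{Screening operators, Nichols algebras and the logarithmic Kazhdan--Lusztig correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

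\begin{abstract}
Let $W$ be the joint kernel, in the vertex algebra of a positive definite even lattice, of exponential screening operators whose charges form a basis. The logarithmic Kazhdan--Lusztig conjecture predicts that $W$ is $C_2$-cofinite and that its modules are the Yetter--Drinfeld modules of the Nichols algebra of the screenings. We determine exactly when this holds. It holds if and only if $W$ is simple, and $W$ is simple if and only if the Nichols algebra is finite-dimensional and $2/(\beta,\beta)$ is an integer for each of its roots $\beta$. No Lie algebra enters the proof, so super and sporadic root systems are covered along with those of Cartan type. In particular, we obtain families of simple irrational $C_2$-cofinite vertex operator algebras with known tensor categories, all of which admit hidden logarithmic intertwining operators.
\end{abstract}

\maketitle
\setcounter{section}{-1}

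\section{Introduction}

On the algebraic side, logarithmic conformal field theory is the study of vertex algebras with modules on which $L(0)$ is not diagonalizable, and of logarithmic intertwining operators among these modules. In \cite{Mi} Milas began a study of such operators for subalgebras of Heisenberg and lattice vertex algebras. He also suggested that the finite logarithmic theories should come from $C_2$-cofinite vertex algebras. The usual way to produce subalgebras of a lattice vertex algebra is to take kernels of screening operators. One would therefore like to know which kernels are $C_2$-cofinite (cf.\ Problem 1 in \cite{AM4}), and what their tensor categories are.

The model case is the triplet algebra $\mathcal{W}(p)$, the kernel of one screening. It is $C_2$-cofinite \cite{AM1}. Its module category is that of a small quasi-quantum group, as predicted in \cite{FGST} and proved in \cite{NT}, \cite{GN}, \cite{CLR}. Analogues attached to root lattices were proposed in \cite{FT} and \cite{AM4}, and Sugimoto proved that they are simple when $p\geq h-1$, where $h$ is the Coxeter number \cite{Su}. A much wider picture is due to Semikhatov and Tipunin \cite{ST} and to Lentner \cite{Le1}. In it, an arbitrary family of screenings determines a Nichols algebra, and the modules of the kernel should be the Yetter--Drinfeld modules of this Nichols algebra. This is the {\em logarithmic Kazhdan--Lusztig conjecture} (see \cite[Section 7.4]{Le3}). The general results on it in \cite{CLR} and \cite{Le2} are conditional on properties of the module category of the kernel.

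The aim of this paper is to settle the conjecture for positive definite lattices and screening charges that form a basis. Let $L$ be a positive definite even lattice with dual lattice $L^\circ$. Let $\Pi=\{\alpha_1,\dots,\alpha_r\}\subset L^\circ$ be a basis of $\h=L\otimes\C$. Define $a\in\h$ by
$$\tfrac12(\alpha_i,\alpha_i)-(a,\alpha_i)=1,\qquad 1\leq i\leq r.$$
We assume that $a\in L^\circ$, which can be arranged by shrinking $L$. Then
$$W=\bigcap_{i=1}^r{\rm Ker}_{V_L}\,\Res_x Y(e^{\alpha_i},x)$$
is a vertex operator algebra of central charge $r-12(a,a)$. Let $\cV$ be the braided category of $V_L$-modules. Let $\B$ be the Nichols algebra of $\bigoplus_i V_{L+\alpha_i}$ in $\cV$; its braiding matrix is $q_{ij}=e^{\pi i(\alpha_i,\alpha_j)}$.

\begin{theorem}\label{main}
The following conditions are equivalent.
\begin{itemize}
\item[(i)] $W$ is simple.
\item[(ii)] $W$ is $C_2$-cofinite and of CFT type, $\B$ is finite-dimensional, and the category of logarithmic $W$-modules is equivalent, as a braided tensor category, to the category of Yetter--Drinfeld $\B$-modules in $\cV$.
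\item[(iii)] $\B$ is finite-dimensional, and $2/(\beta,\beta)$ is an integer for every root $\beta$ of $\B$.
\end{itemize}
\end{theorem}

Condition (iii) is a statement about a Gram matrix. For example, take
\begin{equation}\label{ufo}
\big((\alpha_i,\alpha_j)\big)=\left[\begin{array}{rr}2/3&-7/12\\-7/12&2/3\end{array}\right].
\end{equation}
The positive roots are $\alpha_1$, $2\alpha_1+\alpha_2$, $\alpha_1+\alpha_2$, $\alpha_1+2\alpha_2$, $\alpha_2$. The numbers $2/(\beta,\beta)$ are $3,2,12,2,3$. So $W$ is a simple $C_2$-cofinite vertex operator algebra of central charge $-126$. It is governed by a Nichols algebra of dimension $432$ which is of neither Cartan nor super type. This central charge appears in Semikhatov's list \cite{Se}.

The proof has three parts.

First, dividing a Fock space by the modes of a few exponentials leaves the ring of functions on a space of point configurations. The Virasoro algebra acts on this space with finitely many orbits, so its coinvariants are finite-dimensional. This last step is an idea of Etingof and Schedler \cite{ES}. Together with a bound on the charges, it gives $C_2$-cofiniteness.

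Second, we follow the strategy of \cite{CLR}, \cite{Le2}, which regards $V_L$ as a commutative algebra over $W$ and asks for a splitting functor on its modules. We construct this functor from the order of vanishing of $Y(e^{k\lambda},x)$ as $k\to\infty$.

Third, we transport vectors of $W$ along the Weyl groupoid of $\B$ by means of the Liouville reflection operator \cite{ZZ}, \cite{MO}. A link between this groupoid and free field realizations was anticipated in \cite{Se}, \cite{FL}. The transport expresses a two-point function as a product over the roots, and this yields simplicity.

The paper is organized as follows. Sections 1 and 2 contain preliminaries on screenings and Nichols algebras. In Section 3 we prove $C_2$-cofiniteness, and in Sections 4 and 5 the equivalence of categories. In Section 6 we construct the reflections, and in Section 7 we finish the proof of Theorem \ref{main}. Section 8 contains examples and an application to hidden logarithmic intertwining operators.

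\section{Lattice vertex algebras and screening operators}

Let $M(1)$ be the polynomial algebra in the modes $b(-n)$, $b\in\h$, $n\geq1$. The Fock space of {\em charge} $\mu\in\h$ is $F_\mu=M(1)\otimes e^\mu$. The vector $v=b_1(-n_1)\cdots b_k(-n_k)e^\mu$ has {\em level} $n_1+\cdots+n_k$. Put
$$E^{\pm}(\mu,x)=\exp\Big(\sum_{\pm n>0}\frac{\mu(n)x^{-n}}{-n}\Big),$$
$$Y(v,x)=\ :\partial^{(n_1-1)}b_1(x)\cdots\partial^{(n_k-1)}b_k(x)\,E^-(\mu,x)E^+(\mu,x)\,e^\mu x^{\mu(0)}:,$$
where $\partial^{(n)}$ is the divided derivative. This operator maps $F_\nu$ to $F_{\mu+\nu}\{x\}$. Matrix coefficients of products of such operators, expanded in $x_1-x_2$, give matrix coefficients of their iterates \cite{DL}. For $v\in F_\mu$ we let
$$c_v(\nu)=\text{the coefficient of $e^{\mu+\nu}$ in }Y(v,1)e^\nu .$$
It is a polynomial in $\nu\in\h$.

The irreducible $V_L$-modules are $V_{L+\gamma}=\bigoplus_{\mu\in L+\gamma}F_\mu$, $\gamma\in L^\circ$. Their vertex operators differ from the ones above by nonzero scalars depending only on the charges. We suppress these scalars, since they do not affect kernels or spans. We use the conformal vector $\omega=\omega_{st}+a(-2)\vac$, where $\omega_{st}$ is the standard one. Then $e^\mu$ is primary of weight
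$$h_a(\mu)=\tfrac12(\mu,\mu)-(a,\mu).$$
The operator $L(-1)$ does not depend on $a$. The contragredient of $V_{L+\gamma}$ is $V_{L+2a-\gamma}$, with $F_\mu$ dual to $F_{2a-\mu}$.

For $\beta\in L^\circ$ and $v\in V_L$ let
\begin{equation}\label{screen}
Q_\beta v=\Res_x\,e^{xL(-1)}Y(v,-x)e^\beta .
\end{equation}
By skew-symmetry this is the zero mode of $e^\beta$, so it is a derivation $V_L\to V_{L+\beta}$. It kills $\omega$ if $h_a(\beta)=1$. Thus $W=\bigcap_i{\rm Ker}\,Q_{\alpha_i}$ is a vertex operator subalgebra, and each $Q_{\alpha_i}$ is a $W$-module map. We have $W=\bigoplus_{\mu\in L}W_\mu$, where $W_\mu=W\cap F_\mu$. We call $\lambda\in L$ {\em dominant} if $(\lambda,\alpha_i)\geq0$ for all $i$. In this case $e^\lambda\in W$.

\begin{lemma}\label{lowlevel}
Let $u\in F_\nu$ and $v\in F_\mu$ be nonzero, with components of level at most $\ell$ and $n$, respectively. Then $Y(u,1)v$ has a nonzero component of level at most $\ell+n$.
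\end{lemma}
\begin{proof}
The operator $E^-(\nu,1)$ is the identity plus terms which raise the level, so we may omit it. What remains is a normally ordered polynomial in the operators $\partial^{(k)}b(x)|_{x=1}$, applied to $E^+(\nu,1)v$.

Let $u_{top}$ and $v_{top}$ be the parts of $u$ and $v$ of highest polynomial degree. The modes $b(m)$, $m\geq0$, do not raise the degree, and $E^+(\nu,1)v-v$ has lower degree than $v$. So the part of highest degree in our expression is $\tilde u\,v_{top}$. Here $\tilde u$ is obtained from $u_{top}$ by replacing each $b(-k-1)$ with the creation part of $\partial^{(k)}b(x)|_{x=1}$. That creation part is $b(-k-1)$ plus terms of higher level. Hence the component of lowest level in $\tilde u\,v_{top}$ is the product of those in $u_{top}$ and $v_{top}$. It is nonzero.
\end{proof}

\begin{proposition}\label{form}
\begin{itemize}
\item[(i)] If $W$ is simple, then it is self-dual and of CFT type, and $W_{-\lambda}\neq0$ for every dominant $\lambda$.
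\item[(ii)] Suppose that for every dominant $\mu\in2L$ there is $u\in W_{-\mu}$ with $c_u(\mu)\neq0$. Then $W$ is simple.
\end{itemize}
\end{proposition}
\begin{proof}
We have $Q_{\alpha_i}b(-1)\vac=-(\alpha_i,b)e^{\alpha_i}$, so $W$ has no nonzero vector of charge $0$ and weight $1$. Hence the coefficient of $\vac$ vanishes on $L(1)W$. By \cite{Li} it defines an invariant bilinear form on $W$ with $(\vac,\vac)=1$. This form pairs $W_\mu$ with $W_{-\mu}$. Its radical $I$ is a proper ideal, graded by charge and level.

Suppose that $I=0$. Then all weights in $W_\mu$ are at least
$$\max\big(h_a(\mu),h_a(-\mu)\big)\geq\tfrac12(\mu,\mu),$$
so $W$ is of CFT type. By invariance of the form, a nonzero ideal contains a nonzero vector of weight zero, and hence contains $\vac$. Thus $W$ is simple if and only if $I=0$, and (i) follows.

Suppose that $I\neq0$. Take a nonzero homogeneous $v\in I$ of the smallest possible level. If this level is positive, then $\lambda(n)v\neq0$ for some dominant $\lambda$ and some $n>0$. So $E^+(\lambda,x)v\neq v$, and the lowest coefficient of $Y(e^\lambda,x)v$ has smaller level than $v$. This is impossible. Hence $e^\nu\in I$ for some $\nu$.

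Choose a dominant $\mu\in2L$ with $\mu-\nu$ dominant. Applying $Y(e^{\mu-\nu},x)$ we get $e^\mu\in I$. A vector $u$ as in (ii) would now give $\vac\in I$. This proves (ii).
\end{proof}

\section{Nichols algebras and their roots}

Let ${\rm Vec}^q$ be the category of $\Z\Pi$-graded vector spaces, braided by the bicharacter $q(\mu,\nu)=e^{\pi i(\mu,\nu)}$. The category $\cV$ is pointed, with group $L^\circ/L$ and quadratic form $e^{\pi i(\gamma,\gamma)}$. So there is a braided tensor functor ${\rm Vec}^q\to\cV$ with $\C_\gamma\mapsto V_{L+\gamma}$. It takes the Nichols algebra of $\bigoplus_i\C_{\alpha_i}$ to $\B$, and we use the same letter for both.

We shall need Angiono's theorem \cite[Theorem 4.13]{An}: a finite-dimensional connected $\N$-graded Hopf algebra in ${\rm Vec}^q$ which is generated in degree one is a Nichols algebra. It applies because the $q_{ij}$ are roots of unity.

In the rest of this section $\B$ is finite-dimensional. We recall some facts from \cite{H1}, \cite{HY1}; see also \cite{AA}. There is a finite set $\Delta_+\subset\N\Pi$ of positive roots such that the character of $\B$ is
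$$\prod_{\beta\in\Delta_+}\big(1+z^\beta+\cdots+z^{(p_\beta-1)\beta}\big),$$
where $p_\beta\geq2$ is the order of $q(\beta,\beta)$. In particular, $p_\beta(\beta,\beta)$ is a positive even integer. Condition (iii) of Theorem \ref{main} says that this integer is always $2$.

The {\em bases} of $\Delta=\Delta_+\cup-\Delta_+$ are the sets obtained from $\Pi$ by successive reflections. The reflection of a base $\Pi'$ at $\alpha\in\Pi'$ replaces $\alpha$ by $-\alpha$. It replaces every other $\beta\in\Pi'$ by $\beta+m\alpha$, where $m\geq0$ is the least integer such that
\begin{equation}\label{defm}
m=p_\alpha-1\qquad\text{or}\qquad(\beta,\alpha)+\tfrac m2(\alpha,\alpha)\in\Z .
\end{equation}
Reflecting at $-\alpha$ undoes this operation. Each base $\Pi'$ determines a set $\Delta'_+$ of positive roots, and a reflection at $\alpha$ changes this set only by replacing $\alpha$ with $-\alpha$. Every root lies in some base. Finally, one can pass from $\Pi$ to $-\Pi$ by reflecting at the elements of $\Delta_+$, taken in a suitable order.

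To a base $\Pi'$ we attach the vector
$$a'=a+\sum_{\beta\in\Delta_+\setminus\Delta'_+}(p_\beta-1)\beta .$$

\begin{lemma}\label{numer}
Let $\Pi''$ be the reflection of $\Pi'$ at $\alpha$, and let $p=p_\alpha$. Then $a''=a'+(p-1)\alpha$ and
\begin{equation}\label{normdiff}
(a'',a'')-(a',a')=(p-1)\big(p(\alpha,\alpha)-2h_{a'}(\alpha)\big).
\end{equation}
If $(\alpha,\alpha)=2/p$ and $h_{a'}=1$ on $\Pi'$, then $h_{a''}(-\alpha)=1$ and
\begin{equation}\label{newweight}
h_{a''}(\beta+m\alpha)=1-(p-1-m)\big((\beta,\alpha)+m/p\big),\qquad\beta\in\Pi'\setminus\{\alpha\}.
\end{equation}
\end{lemma}
\begin{proof}
The formula for $a''$ follows from the way $\Delta'_+$ changes. For the rest, expand and use $(a',\beta)=\frac12(\beta,\beta)-h_{a'}(\beta)$.
\end{proof}

Let $\B^-$ be the Nichols algebra of $\bigoplus_i\C_{-\alpha_i}$. For $\gamma\in\Z\Pi$ let $N(\gamma)=\Hom(\B^-,\C_\gamma)$ be the Yetter--Drinfeld $\B^-$-module in ${\rm Vec}^q$ coinduced from the trivial comodule $\C_\gamma$. The next lemma is a standard case of linkage (cf.\ \cite{HY2}).

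\begin{lemma}\label{link}
For every base $\Pi'$, the trivial module $\C_0$ is a composition factor of $N(a-a')$.
\end{lemma}
\begin{proof}
Yetter--Drinfeld modules are graded modules for the Drinfeld double, with the Cartan part acting through the grading. The simple ones are determined by their lowest weights, so their characters are linearly independent. The Lusztig isomorphisms of \cite{H2} give a triangular decomposition of the double with positive roots $\Delta'_+$. The corresponding coinduced module of weight zero contains $\C_0$. Its character is
$$\prod_{\beta\in\Delta'_+}\big(1+\cdots+z^{(p_\beta-1)\beta}\big)=z^{a-a'}\prod_{\beta\in\Delta_+}\big(1+\cdots+z^{(p_\beta-1)\beta}\big),$$
which is also the character of $N(a-a')$.
\end{proof}

\section{$C_2$-cofiniteness of lattice modules}

The following theorem makes no reference to screenings, and holds for any $a\in L^\circ$. As usual, $Y(u,x)=\sum_nu_nx^{-n-1}$.

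\begin{theorem}\label{cofinite}
Let $U\subseteq V_L$ be a vertex subalgebra containing $\omega$ and $e^{\lambda_1},\dots,e^{\lambda_r}$, where the $\lambda_i$ form a basis of $\h$. Suppose that $U\cap F_\nu\neq0$ for some $\nu=-\sum_in_i\lambda_i$ with all $n_i>0$. Then, for every $\gamma\in L^\circ$, the subspace
$$C={\rm span}\{u_{-n}v:\ u\in U,\ v\in V_{L+\gamma},\ n\geq2\}$$
has finite codimension in $V_{L+\gamma}$.
\end{theorem}

We need two lemmas. In both of them $\mu\in L+\gamma$.

\begin{lemma}\label{large}
Let $u\in U\cap F_\eta$ be nonzero and of level $\ell$. If $(\eta,\mu-\eta)>2\ell$, then $F_\mu\subseteq C$.
\end{lemma}
\begin{proof}
Let $\theta$ be a nonzero functional on the level $n$ subspace of $F_\mu$. We view it as a vector of level $n$ in $F_{2a-\mu}$. The transpose of $Y(u,1)$ is a nonzero multiple of $Y(e^{L(1)}u,1)$. By Lemma \ref{lowlevel} there is $v\in F_{\mu-\eta}$, of level $m\leq n+\ell$, such that $\theta(Y(u,x)v)\neq0$. By comparing weights, this expression is a multiple of $x^k$, where
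$$k=(\eta,\mu-\eta)+n-\ell-m\geq(\eta,\mu-\eta)-2\ell\geq1 .$$
So $\theta$ does not vanish on $u_{-k-1}v\in C$.
\end{proof}

\begin{lemma}\label{fixed}
The image of $F_\mu$ in $V_{L+\gamma}/C$ is finite-dimensional.
\end{lemma}
\begin{proof}
We identify every Fock space with $M(1)$. Write $E^-(\lambda_i,x)=\sum_{k\geq0}s_{i,k}x^k$. The elements $s_{i,k}$, $k\geq1$, are free polynomial generators of $M(1)$. Choose $d\geq1$ with $d\geq-(\lambda_i,\mu-\lambda_i)$ for all $i$. For $k>d$ and $f\in M(1)$, the coefficient of $x^k$ in $E^-(\lambda_i,x)E^+(\lambda_i,x)f$ lies in $C$.

Now $E^+(\lambda_i,x)^{-1}f$ is a finite sum $\sum_{j\geq0}f_jx^{-j}$. Therefore
$$s_{i,k}f=\sum_{j\geq0}{\rm Coeff}_{x^{k+j}}E^-(\lambda_i,x)E^+(\lambda_i,x)f_j\in C,\qquad k>d .$$
So $C$ contains the ideal $J$ generated by the $s_{i,k}$ with $k>d$.

The quotient $M(1)/J$ is the ring of functions on $X=({\rm Sym}^d\,\C)^r\cong\C^{rd}$, via
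$$E^-(\lambda_i,x)\mapsto\prod_{j=1}^d(1-t_{ij}x),\qquad\lambda_i(-k)\mapsto-\sum_{j=1}^dt_{ij}^k .$$
For $n\geq1$, the operator $L(-n)$ on $F_\mu$ is the sum of a multiplication operator and the derivation $b(-k)\mapsto k\,b(-k-n)$. Hence it preserves $J$, and it acts on $\C[X]$ as $\xi_n+g_n$, where $g_n\in\C[X]$ and
$$\xi_n=\sum_{i,j}t_{ij}^{n+1}\frac{\partial}{\partial t_{ij}} .$$
Since $L(-n)=\omega_{-n+1}$, the image of $F_\mu$ is a quotient of
$$\C[X]\Big/\sum_{n\geq3}(\xi_n+g_n)\C[X]=\mathcal{M}\otimes_{\mathcal D}\C[X],\qquad\mathcal M=\mathcal D\Big/\sum_{n\geq3}(\xi_n+g_n)\mathcal D .$$
Here $\mathcal D$ is the Weyl algebra of $X$. By Bernstein's theorem on direct images \cite[Theorem 3.2.3]{HTT}, this space is finite-dimensional if the right $\mathcal D$-module $\mathcal M$ is holonomic.

Every covector in the characteristic variety of $\mathcal M$ annihilates all $\xi_n$, $n\geq3$. Let $X_m\subset X$ be the locus where the $t_{ij}$ take exactly $m$ distinct nonzero values. Then $\dim X_m\leq m$. Fix a point of $X_m$, with values $\tau_1,\dots,\tau_m$ of total multiplicities $e_1,\dots,e_m>0$. At this point
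$$\xi_n\Big(\frac1k\sum_{i,j}t_{ij}^k\Big)=\sum_{l=1}^me_l\,\tau_l^{n+k}.$$
This matrix, indexed by $n\geq3$ and $k\geq1$, has rank $m$ by the Vandermonde determinant. So the $\xi_n$ span a subspace of dimension at least $m$ in the tangent space. The part of the characteristic variety over $X_m$ therefore has dimension at most $m+(\dim X-m)$. Hence $\mathcal M$ is holonomic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cofinite}]
Apply Lemma \ref{large} to the vectors $e^{\lambda_i}$ and to a homogeneous vector of $U\cap F_\nu$. It follows that $F_\mu\subseteq C$ unless $(\lambda_1,\mu),\dots,(\lambda_r,\mu)$ and $(\nu,\mu)$ are all below a fixed constant. These inequalities define a bounded set, so only finitely many charges remain. Now use Lemma \ref{fixed}.
\end{proof}

\begin{corollary}\label{c2}
If $W$ is simple, then it is $C_2$-cofinite.
\end{corollary}
\begin{proof}
Choose dominant vectors $\lambda_1,\dots,\lambda_r$ forming a basis of $\h$. By Proposition \ref{form}, Theorem \ref{cofinite} applies to $U=W$ with $\nu=-\sum_i\lambda_i$. Dualizing $W\subset V_L$ gives a surjection of $W$-modules $V_{L+2a}\to W'\cong W$. It maps $C$ into $C_2(W)$.
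\end{proof}

\section{Valuations and logarithmic intertwining operators}

In this section and the next we assume that $W$ is simple. Then $W$ is self-dual, $C_2$-cofinite and of CFT type. Let $\cC$ be the category of logarithmic (that is, grading-restricted generalized) $W$-modules. It is a finite abelian braided monoidal category, in which $X\boxtimes X_1$ is the target of a universal logarithmic intertwining operator \cite{Hu}, \cite{HLZ}. By McRae's theorem \cite[Theorem 1.3]{Mc}, it is rigid and its braiding is nondegenerate.

A {\em graded} module is an object $X=\bigoplus_{\mu\in L^\circ}X_\mu$ of $\cC$ such that the modes of $W_\nu$ map $X_\mu$ to $X_{\mu+\nu}$. We write $X\langle\delta\rangle$ for $X$ with all degrees lowered by $\delta\in L^\circ$. Lattice modules are graded by charge. Thus
$$Q_{\alpha_i}:V_L\longrightarrow V_{L+\alpha_i}\langle\alpha_i\rangle$$
preserves degrees. Graded modules and degree preserving maps form a category $\cC^{\gr}$. Since modules are finitely generated, every $W$-module map between graded modules is a finite sum of homogeneous ones.

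\begin{lemma}\label{graded}
The braided monoidal structure of $\cC$ lifts to $\cC^{\gr}$, and $\cC$ has a graded projective generator.
\end{lemma}
\begin{proof}
The torus $T=\Hom(L^\circ,\C^\times)$ acts on $W$, and compatibly on every graded module. Let $X,X_1$ be graded, and let $\cY$ be the universal intertwining operator. By universality $T$ acts on $X\boxtimes X_1$, with $t\,\cY(y,x)y_1=\cY(ty,x)ty_1$. The coefficients of the series $\cY(y,x)y_1$ span $X\boxtimes X_1$, so this action defines a grading. The unit, associativity and braiding isomorphisms are characterized by their effect on such series and on their products and iterates. Hence they preserve degrees.

For large $n$, consider the functor which takes a module to the sum of its generalized weight spaces with real part of the weight at most $n$. It is exact and faithful. So it is represented by a projective generator $P$, which is generated by the universal element $y\in P$. Twisting a module by $t\in T$ does not change the value of the functor. Hence $T$ acts on $P$, compatibly with its action on $W$, and fixes $y$. It follows that $P$ is graded.
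\end{proof}

Fix $\lambda\in L$ with $(\lambda,\alpha_i)>0$ for all $i$. For a vector $y$ in a $W$-module, let $\val_k(y)\in\Z\cup\{\infty\}$ be the order at $x=0$ of $Y(e^{k\lambda},x)y$. Put
$$\val(y)=\liminf_{k\to\infty}\frac{\val_k(y)}{k}.$$
If $y\in F_\mu\subset V_{L+\gamma}$ is nonzero and of level at most $\ell$, then $\val_k(y)$ lies between $k(\lambda,\mu)-\ell$ and $k(\lambda,\mu)$. So
\begin{equation}\label{valfock}
\val(y)=(\lambda,\mu),\qquad0\neq y\in F_\mu .
\end{equation}

\begin{lemma}\label{val}
\begin{itemize}
\item[(i)] We always have $\val(y)>-\infty$.
\item[(ii)] Let $\cY$ be a logarithmic intertwining operator among $W$-modules, and let $y_3$ be a coefficient of $\cY(y_1,x)y_2$. Then $\val(y_3)\geq\val(y_1)+\val(y_2)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Take integers $m\leq\val_1(y)$ and $n\leq\val_k(y)$. The fields of $e^\lambda$ and $e^{k\lambda}$ commute. Hence
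$$Y(e^\lambda,x_1)Y(e^{k\lambda},x_2)y=x_1^mx_2^n\,G(x_1,x_2)$$
for a power series $G$. The leading term of $Y(e^\lambda,x)e^{k\lambda}$ is $x^{k(\lambda,\lambda)}e^{(k+1)\lambda}$. So $G=(x_1-x_2)^{k(\lambda,\lambda)}G_1$ for a power series $G_1$, and $Y(e^{(k+1)\lambda},x)y=x^{m+n}G_1(x,x)$. By induction, $\val_k(y)\geq k\,\val_1(y)$.

(ii) Take integers $m\leq\val_k(y_1)$ and $n\leq\val_k(y_2)$. Multiply the Jacobi identity for $e^{k\lambda}$, $y_1$, $y_2$ by $x_0^{-m}x_1^{j-n}$, where $j\geq0$, and apply $\Res_{x_0}\Res_{x_1}$. The terms containing $Y(e^{k\lambda},x_1)y_2$ and $Y(e^{k\lambda},x_0)y_1$ vanish. Therefore
$$(1-x_2/x_1)^{-m}\,Y(e^{k\lambda},x_1)\cY(y_1,x_2)y_2$$
involves only powers $x_1^i$ with $i\geq m+n$.

Let $y_3$ be the coefficient of $x_2^{c+d}\log^l(x_2)$, where $d\in\N$ and $c$ is the lowest exponent in its class modulo $\Z$. Multiplying back by $(1-x_2/x_1)^m$ gives $\val_k(y_3)\geq m+n-d$. Since $d$ does not depend on $k$, the assertion follows.
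\end{proof}

For a nonzero graded module $X$ we define its {\em slope}
$$s(X)=\inf\{\val(y)-(\lambda,\mu):\ \mu\in L^\circ,\ 0\neq y\in X_\mu\}.$$

\begin{proposition}\label{slope}
Let $X$ and $X_1$ be nonzero graded modules.
\begin{itemize}
\item[(i)] $s(X)$ is finite, and every nonzero graded quotient of $X$ has slope at least $s(X)$.
\item[(ii)] $s(X\boxtimes X_1)\geq s(X)+s(X_1)$.
\item[(iii)] Every nonzero graded submodule of $V_{L+\gamma}\langle\delta\rangle$ has slope $(\lambda,\delta)$.
\item[(iv)] $s(V_L/W)>0$.
\end{itemize}
\end{proposition}
\begin{proof}
Part (ii) follows from Lemma \ref{val}(ii), and (iii) follows from (\ref{valfock}). The screenings embed $V_L/W$ in $\bigoplus_iV_{L+\alpha_i}\langle\alpha_i\rangle$, which gives (iv). The statement on quotients is clear.

Apply Lemma \ref{val}(ii) and (\ref{valfock}) to the action of $W$ on $X$. They show that the infimum is attained on a finite set of homogeneous generators. So $s(X)>-\infty$. If $s(X)=\infty$, then $\val=\infty$ on all of $X$. The nonzero intertwining operator of type $\binom{W'}{X\ X'}$ would then produce a nonzero vector of $W'\cong W$ with infinite valuation. This contradicts (\ref{valfock}).
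\end{proof}

\section{The equivalence with Yetter--Drinfeld modules}

We use the following general results.

\smallskip
\noindent(A) The extension $A=V_L$ is a commutative algebra in $\cC$. Let $\cA$ be the category of its modules in $\cC$. A module $N$ with action $m_N$ is {\em local} if $m_N\circ c^2=m_N$, where $c^2$ is the double braiding on $A\boxtimes N$. The local modules form the braided category $\cV$ \cite{HKL}, \cite{CKM}.

\smallskip
\noindent(B) A simple algebra in a finite tensor category is exact \cite{CST}. Since $A$ is simple and $\cC$ is nondegenerate, $\cA$ is a finite tensor category whose Drinfeld center is $Z(\cA)\simeq\cC\boxtimes\cV^{rev}$ \cite{SY}. Under this equivalence the forgetful functor restricts to $X\mapsto A\boxtimes X$ on $\cC$, and to the inclusion on $\cV$. In particular, $\cC$ is the centralizer of $\cV^{rev}$ in $Z(\cA)$.

\smallskip
\noindent(C) Let $\mathcal E$ be a semisimple pointed braided category, contained in a tensor category $\mathcal T$, and suppose that the inclusion lifts to a braided functor $\mathcal E^{rev}\to Z(\mathcal T)$. Let $\Psi:\mathcal T\to\mathcal E$ be an exact faithful tensor functor which is the identity on $\mathcal E$ and takes these half-braidings to the braiding of $\mathcal E^{rev}$. Then $\Psi$ identifies $\mathcal T$ with the category of comodules in $\mathcal E$ over a Hopf algebra $H$ in the ind-completion of $\mathcal E$, spanned by matrix coefficients \cite{Ma}, \cite{BLV}. The centralizer of $\mathcal E^{rev}$ in $Z(\mathcal T)$ is then the category of Yetter--Drinfeld $H$-modules in $\mathcal E$ \cite{Be}, \cite{LW}.

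\smallskip
Let $\cA^{\gr}$ be the category of $A$-modules in $\cC^{\gr}$, and let $\cV^{\gr}$ be its subcategory of local modules. On a graded $V_L$-module, the difference between charge and degree commutes with $V_L$. So $\cV^{\gr}$ is semisimple and pointed, with simple objects $V_{L+\gamma}\langle\delta\rangle$. Slopes of simple objects add under the tensor product of $\cV^{\gr}$.

If $P$ is as in Lemma \ref{graded}, then $P_A=A\boxtimes P$ is a graded projective generator of $\cA$. The category $\cA^{\gr}$ is rigid. Indeed, $T$ acts on the dual $N^*$ of a graded module $N$. This action comes from a grading because $\Hom_\cA(P_A,N^*)=\Hom_\cA(P_A\otimes_AN,A)$ is graded.

\begin{lemma}\label{pointed}
Every simple object of $\cA^{\gr}$ is local. If $0\to N_1\to N\to N_2\to0$ is a nonsplit extension of simple objects of $\cA^{\gr}$, then $s(N_1)>s(N_2)$.
\end{lemma}
\begin{proof}
For any $N$ in $\cA^{\gr}$, the map $m_N\circ(c^2-1)$ vanishes on $W\boxtimes N$. So it induces a map of graded $W$-modules
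$$d_N:(A/W)\boxtimes N\longrightarrow N.$$
This map is natural in $N$, and it vanishes exactly when $N$ is local.

Let $N$ be simple and suppose that $d_N\neq0$. Then the image of $d_N$ generates $N$, so $N$ is a quotient of $A\boxtimes(A/W)\boxtimes N$. By Proposition \ref{slope},
$$s(N)\geq s(A)+s(A/W)+s(N)>s(N).$$
This is impossible, because $s(N)$ is finite.

Now let $N$ be a nonsplit extension. It is not local, since $\cV^{\gr}$ is semisimple. As $d_{N_1}$ and $d_{N_2}$ vanish, $d_N$ induces a nonzero map $(A/W)\boxtimes N_2\to N_1$. Its image has slope $s(N_1)$ by Proposition \ref{slope}(iii). Hence $s(N_1)\geq s(A/W)+s(N_2)>s(N_2)$.
\end{proof}

\begin{theorem}\label{equiv}
If $W$ is simple, then $\B$ is finite-dimensional, and $\cC$ is braided equivalent to the category of Yetter--Drinfeld $\B$-modules in $\cV$. Moreover, $(a',a')\leq(a,a)$ for every base $\Pi'$.
\end{theorem}
\begin{proof}
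{\em Step 1: the splitting functor.} By Lemma \ref{pointed}, every $N$ in $\cA^{\gr}$ has a unique finite filtration by subobjects $N_{\geq c}$ such that the composition factors of $N_{\geq c}$ have slope at least $c$, and those of $N/N_{\geq c}$ have slope less than $c$. The successive quotients are semisimple, because simple objects of equal slope have no extensions. Passing to the associated graded object gives an exact faithful functor
$$\Psi:\cA^{\gr}\longrightarrow\cV^{\gr},$$
which is the identity on $\cV^{\gr}$.

The tensor product of $\cA^{\gr}$ is exact, and slopes of simple objects add. So, by uniqueness, the filtration of a tensor product is the product of the filtrations. This makes $\Psi$ a tensor functor. The half-braiding of a local module with $N$ is natural in $N$. It therefore respects the filtration and induces the half-braiding with $\Psi(N)$.

By (C), $\cA^{\gr}$ is the category of comodules over a Hopf algebra $H$. Every object of $\cA^{\gr}$ is a quotient of a sum of shifts of $P_A$. So $H$ is spanned by the matrix coefficients of $P_A$, and has finite length.

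\smallskip
{\em Step 2: forgetting the grading.} The objects of $\cA^{\gr}$, with the morphism spaces $\bigoplus_\delta\Hom(N,N_1\langle\delta\rangle)$, form a full monoidal subcategory of $\cA$. It contains $\cV$ and a projective generator. The same holds for graded $H$-comodules inside the category of all $H$-comodules in $\cV$. By taking cokernels of maps between projectives, we obtain a tensor equivalence between $\cA$ and the latter category. It respects the half-braidings of the objects of $\cV$.

Now (B) and (C) give a braided equivalence $\Theta$ from $\cC$ to Yetter--Drinfeld $H$-modules in $\cV$. The comodule underlying $\Theta(X)$ corresponds to $A\boxtimes X$. If $X$ is graded, then so are $A\boxtimes X$ and its half-braiding. In that case $\Theta(X)$ is a Yetter--Drinfeld module in $\cV^{\gr}$. This graded version of $\Theta$ is exact and fully faithful, and the shifts of $\Theta(P)$ are projective generators of its target. So it is an equivalence as well.

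\smallskip
{\em Step 3: identifying $H$.} The right adjoint of $X\mapsto A\boxtimes X$ is restriction to $W$. The right adjoint of the functor that forgets the $H$-action is coinduction. So, for $N$ in $\cV^{\gr}$, we have an isomorphism of $H$-modules
$$\Theta(N)\cong\Hom(H,N).$$
It preserves degrees, since the counit $m_N$ of the adjunction does.

Put $S_i=V_{L+\alpha_i}\langle\alpha_i\rangle$, and write $\vac$ for the unit object of $\cV^{\gr}$. The screening $Q_{\alpha_i}$ becomes a nonzero $H$-linear map $\Hom(H,\vac)\to\Hom(H,S_i)$. Such a map is the transpose of right multiplication by a nonzero morphism $x_i:S_i^*\to H$. The joint kernel of the screenings is the unit object $W$. Therefore
$$H=\vac\oplus\sum_iHx_i .$$
Long products of the $x_i$ vanish, since $H$ has only finitely many degrees. Iterating the last formula, we see that the $x_i$ generate $H$.

Hence $H$ lies in the subcategory spanned by the objects $V_{L+\gamma}\langle\gamma\rangle$, $\gamma\in\Z\Pi$. This subcategory has the same quadratic form as ${\rm Vec}^q$, so it is braided equivalent to it. Graded by height, $H$ is finite-dimensional, connected and generated in degree one. Angiono's theorem gives $H=\B^-$. The braided autoequivalence $\gamma\mapsto-\gamma$ of $\cV$ takes $\B^-$ to $\B$. This proves the first assertion.

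\smallskip
{\em Step 4: the inequality.} Let $\gamma=a-a'$. Then $\Theta(V_{L+\gamma}\langle\gamma\rangle)=N(\gamma)$. By Lemma \ref{link}, $W$ is a graded subquotient of $V_{L+\gamma}\langle\gamma\rangle$. The degree zero part of this module is $F_\gamma$, so $F_\gamma$ contains a vector of weight zero. Thus
$$(a',a')-(a,a)=2h_a(\gamma)\leq0 .\qedhere$$
\end{proof}

\section{The reflection operator}

We no longer assume that $W$ is simple. Let $(\alpha,\alpha)=2/p$, where $p\geq2$ is an integer. We first work with the rank one space $\C\alpha$. Put $\varpi=p\alpha/2$, so that $(\varpi,\alpha)=1$, and write $F(t)$ for the rank one Fock space of charge $t\varpi$. Let $\omega^\alpha$ be the conformal vector for which $e^\alpha$ has weight one. Its central charge is $1-6(p-1)^2/p$, and $e^{t\varpi}$ has weight $pt^2/4+(p-1)t/2$. This weight is unchanged by
$$t\longmapsto t^*=-t-2+2/p .$$
By the Kac determinant formula, $F(t)$ is an irreducible Verma module when $pt\notin\Z$.

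Let $K_n\subset F(n)$, $n\in\Z$, be the kernel of $Q_\alpha$, and put $K=\bigoplus_nK_n$. The vectors
$$y^-=e^\varpi\in K_1,\qquad y^+=\Res_xY(e^{-2\varpi},x)e^\varpi\in K_{-1}$$
are primary of the same weight. We use two known facts \cite{AM1}, \cite{AM3}, \cite{NT}.

\smallskip
\noindent(T1) $K$ is the doublet algebra. It is generated by $\omega^\alpha$, $y^-$ and $y^+$.

\smallskip
\noindent(T2) $\bigoplus_nK_{2n}$ is the triplet algebra $\mathcal W(p)$. Its irreducible modules are determined by their lowest weights. For $0\leq m\leq p-1$, the vector $e^{-m\varpi/p}$ generates an irreducible $\mathcal W(p)$-module and spans its lowest weight space.

\smallskip
Choose a nowhere vanishing function $g$ on $\C\setminus\frac1p\Z$ with
$$g(t+1)=\binom{pt+2p-2}{p-1}g(t).$$
For $pt\notin\Z$, let $R_t:F(t)\to F(t^*)$ be the Virasoro isomorphism with $R_t(e^{t\varpi})=g(t)e^{t^*\varpi}$.

\begin{lemma}\label{sigma}
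There is a linear bijection $\sigma:K\to K$ which fixes $\omega^\alpha$, maps $K_n$ to $K_{-n}$, and satisfies $\sigma(Y(u,x)v)=Y(\sigma u,x)\sigma v$ and
\begin{equation}\label{match}
R_{t+n}Y(u,x)=Y(\sigma u,x)R_t,\qquad u\in K_n,\quad pt\notin\Z .
\end{equation}
\end{lemma}
\begin{proof}
Call $(u,u')\in F(n)\times F(-n)$ a {\em matched pair} if $R_{t+n}Y(u,x)=Y(u',x)R_t$ whenever $pt\notin\Z$. By Lemma \ref{lowlevel}, each member of a matched pair determines the other. Iterates are obtained by re-expanding products. So, if $(u,u')$ and $(v,v')$ are matched, then so are the corresponding coefficients of $Y(u,x)v$ and $Y(u',x)v'$. Clearly $(\vac,\vac)$ and $(\omega^\alpha,\omega^\alpha)$ are matched.

A primary field of given weight between two irreducible Verma modules is determined by its matrix coefficient between the lowest weight vectors. We have $c_{y^-}=1$ and
$$c_{y^+}(t\varpi)=\Res_x\,x^{-p}(1+x)^{-pt}=\binom{-pt}{p-1}.$$
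The definition of $g$ gives
$$g(t+1)=\binom{-pt^*}{p-1}g(t),\qquad g(t-1)\binom{-pt}{p-1}=(-1)^{p-1}g(t).$$
These identities say that $(y^-,y^+)$ and $(y^+,(-1)^{p-1}y^-)$ are matched. By (T1), the pairs generated by the ones we have found form the graph of a bijection $\sigma:K\to K$.
\end{proof}

We return to $\h$. For a base $\Pi'$ and $\mu\in L$, let $W_\mu(\Pi')\subset F_\mu$ be the joint kernel of the $Q_\beta$, $\beta\in\Pi'$.

\begin{lemma}\label{twocases}
Assume condition {\rm(iii)} of Theorem \ref{main}. Let $\alpha\neq\beta$ belong to a base $\Pi'$. Put $p=p_\alpha$ and $t=(\beta,\alpha)$, and let $m$ be as in {\rm(\ref{defm})}. Then either $t=-m/p$, or $pt\notin\Z$ and $m=p-1$. Moreover, $h_{a'}=1$ on $\Pi'$.
\end{lemma}
\begin{proof}
If $pt\notin\Z$, then $m=p-1$. Otherwise $k=t+m/p$ is an integer, and
$$(\beta+m\alpha,\beta+m\alpha)=(\beta,\beta)+2mk .$$
All roots have norm in $(0,1]$, so $mk=0$. If $m=0$, then $|k|=|t|<1$ by the Cauchy--Schwarz inequality. So $k=0$ in any case. The last assertion follows from Lemma \ref{numer}, by induction on the number of reflections.
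\end{proof}

\begin{proposition}\label{reflect}
Assume condition {\rm(iii)} of Theorem \ref{main}. Let $\Pi''$ be the reflection of $\Pi'$ at $\alpha$, and let $p=p_\alpha$. Let $\mu\in2L$ satisfy $n=(\mu,\alpha)\geq0$. Then there is a linear map $\rho:W_\mu(\Pi')\to W_\mu(\Pi'')$ such that, for all $\nu\in\h$,
\begin{equation}\label{coeff}
c_{\rho v}\big(\nu+(p-1)\alpha\big)=c_v(\nu)\prod_{j=0}^{n-1}\binom{p(\nu,\alpha)+pj+2p-2}{p-1}.
\end{equation}
\end{proposition}
\begin{proof}
The splitting $\h=\C\alpha\oplus\alpha^\perp$ gives $F_\nu=F((\nu,\alpha))\otimes F^\perp_\nu$ for every $\nu$. Here $W_\mu(\Pi')\subset K_n\otimes F^\perp_\mu$, and $n$ is even. The orthogonal reflection $s_\alpha$ acts on the sum of all Fock spaces, compatibly with $Y$ and $L(-1)$. Put
$$\rho=s_\alpha\circ(\sigma\otimes1):\ K_n\otimes F^\perp_\mu\longrightarrow F_\mu .$$

Let $v\in W_\mu(\Pi')$. We must show that $(\sigma\otimes1)v$ is killed by the screenings with charges in $s_\alpha\Pi''$. For the charge $\alpha$ this is clear. The other charges are $\bar\beta=s_\alpha(\beta+m\alpha)$, with $\beta\in\Pi'\setminus\{\alpha\}$. The vectors $\beta$ and $\bar\beta$ have the same component in $\alpha^\perp$. With $t=(\beta,\alpha)$, we have $\bar t=(\bar\beta,\alpha)=-t-2m/p$. We claim that there is a Virasoro homomorphism $\Phi$ such that
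$$\Phi\,Y(u,x)e^{t\varpi}=Y(\sigma u,x)e^{\bar t\varpi},\qquad u\in K_n .$$

We consider the two cases of Lemma \ref{twocases}. If $pt\notin\Z$ and $m=p-1$, then $\bar t=t^*$. By (\ref{match}) we may take $\Phi=g(t)^{-1}R_{t+n}$. If $t=-m/p$, then $\bar t=t$. By (T2), the $\mathcal W(p)$-module generated by $e^{t\varpi}$ is isomorphic to its twist by $\sigma$. We take for $\Phi$ the isomorphism that fixes $e^{t\varpi}$. This proves the claim.

The map $\Phi\otimes1$ commutes with $L(-1)$. So (\ref{screen}) gives
$$Q_{\bar\beta}(\sigma\otimes1)v=(\Phi\otimes1)Q_\beta v=0 .$$

Finally, (\ref{match}) gives $g(t+n)\,c_u(t\varpi)=g(t)\,c_{\sigma u}(t^*\varpi)$ for $u\in K_n$ and $pt\notin\Z$. Since $s_\alpha(t^*\varpi)=t\varpi+(p-1)\alpha$, this is (\ref{coeff}) when $p(\nu,\alpha)\notin\Z$. Both sides of (\ref{coeff}) are polynomials in $\nu$, so it holds in general.
\end{proof}

\section{Simplicity of $W$: The proof of the main theorem}

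\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{form}, Corollary \ref{c2} and Theorem \ref{equiv}, (i) implies (ii). Conversely, (ii) implies (i), because the unit object in the category of Yetter--Drinfeld modules is simple.

\smallskip
{\em (i) implies (iii).} By Theorem \ref{equiv}, $\B$ is finite-dimensional. Call a base $\Pi'$ {\em good} if $(a',a')=(a,a)$ and $h_{a'}\leq1$ on $\Pi'$. The base $\Pi$ is good.

Let $\Pi'$ be good, and let $\Pi''$ be its reflection at $\alpha$. The left side of (\ref{normdiff}) is at most zero by Theorem \ref{equiv}. The right side is at least zero, since $p_\alpha(\alpha,\alpha)\geq2$. Hence
$$(\alpha,\alpha)=2/p_\alpha,\qquad h_{a'}(\alpha)=1,\qquad(a'',a'')=(a,a).$$
This holds for every $\alpha\in\Pi'$. In particular, $|(\beta,\alpha)|<1$ for distinct $\alpha,\beta\in\Pi'$.

If $m<p-1$ in (\ref{newweight}), then $(\beta,\alpha)+m/p$ is an integer greater than $-1$. So $h_{a''}\leq1$ on $\Pi''$, and $\Pi''$ is good. It follows that all bases are good. Every root lies in a base, so (iii) holds.

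\smallskip
{\em (iii) implies (i).} Choose bases $\Pi=\Pi_0,\Pi_1,\dots,\Pi_N=-\Pi$ such that $\Pi_k$ is the reflection of $\Pi_{k-1}$ at a root $\beta_k\in\Delta_+$. Write $p_k=p_{\beta_k}$, and let $a_k$ be the vector attached to $\Pi_k$.

Let $\mu\in2L$ be dominant. Then $u_N=e^{-\mu}$ lies in $W_{-\mu}(\Pi_N)$. We apply Proposition \ref{reflect} to the base $\Pi_k$, the root $\alpha=-\beta_k$ and the charge $-\mu$. This is allowed, because $n=(\mu,\beta_k)\geq0$. For $k=N,\dots,1$ we obtain vectors
$$u_{k-1}=\rho(u_k)\in W_{-\mu}(\Pi_{k-1}).$$

Put $\nu_k=\mu-a+a_k$, so that $\nu_0=\mu$ and $\nu_{k-1}=\nu_k+(p_k-1)\alpha$. By Lemma \ref{twocases} we have $(a_k,\alpha)=1/p_k-1$. Therefore
$$p_k(\nu_k,\alpha)=-p_kn+p_k(a,\beta_k)+1-p_k .$$
Substitute this in (\ref{coeff}), replace $j$ by $n-1-j$, and use $c_{u_N}=1$. The result is
$$c_{u_0}(\mu)=\prod_{k=1}^N\ \prod_{j=0}^{(\mu,\beta_k)-1}\binom{p_k(a,\beta_k)-p_kj-1}{p_k-1}.$$
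We have $(a,\alpha_i)=1/p_{\alpha_i}-1<0$ for all $i$, so $(a,\beta_k)<0$ for all $k$. Thus every binomial coefficient in the product has a negative upper entry, and is nonzero. Since $u_0\in W_{-\mu}$, Proposition \ref{form}(ii) shows that $W$ is simple.
\end{proof}

\begin{remark}
If (iii) fails, then $W$ is not simple and the conjectured equivalence cannot hold as stated in (ii). Theorem \ref{main} does not decide whether such a $W$ is $C_2$-cofinite. We also make no claim about indefinite lattices.
\end{remark}

\section{Examples and hidden logarithmic intertwining operators}

Following \cite{Mi}, a logarithmic intertwining operator is called {\em hidden} if it involves $\log(x)$ although two of its three modules are ordinary.

\begin{corollary}
Suppose that the conditions of Theorem \ref{main} hold. Then $W$ is irrational and has exactly $|L^\circ/L|$ irreducible modules, namely the socles of the modules $V_{L+\gamma}$. There is a hidden logarithmic intertwining operator of type $\binom{P}{S\ \ X}$ with $S$ and $X$ irreducible.
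\end{corollary}
\begin{proof}
We use the notation of Section 5. Since $H$ is connected and graded, the $H$-socle of $\Hom(H,V_{L+\gamma})$ is the simple object $V_{L+\gamma}$ of $\cV$. So the $W$-modules $V_{L+\gamma}$ have irreducible and pairwise nonisomorphic socles. In particular, $V_L\neq W$ is not completely reducible. If $Z$ is irreducible, then $A\boxtimes Z$ has a simple quotient in $\cA$, which is some $V_{L+\gamma}$. Hence $Z$ embeds in $V_{L+\gamma}$.

By \cite{AM2}, the space $V_L\oplus V_{L+\alpha_1}$ has a $W$-module structure in which the nilpotent part of $L(0)$ is $Q_{\alpha_1}\neq0$. So $L(0)$ is not diagonalizable on the projective cover $P$ of some irreducible module $Z$. By \cite{GR}, the modular tensor category $\cC$ has a simple projective object $S$. Let $X$ be an irreducible submodule of $S^*\boxtimes Z$. Then $S\boxtimes X$ is projective and maps onto $Z$, so it maps onto $P$. The corresponding intertwining operator involves $\log(x)$, since otherwise its coefficients would be eigenvectors of $L(0)$.
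\end{proof}

To verify (iii), it suffices to check that the rule (\ref{defm}) produces only finitely many bases, each consisting of vectors of norm $2/p$ for integers $p\geq2$. The Nichols algebra is then finite-dimensional by \cite{H1}.

\smallskip
\noindent{\bf Example 1.} Let $\Pi$ be a base of a finite root system of any type, scaled so that the long roots have norm $2/p$, $p\geq2$. The rule (\ref{defm}) gives the usual Weyl reflections, so (iii) holds. In simply-laced type, with $L=\sqrt p\,Q$ for the root lattice $Q$, we get the algebras of \cite{FT}, \cite{AM4}.

\smallskip
\noindent{\bf Example 2.} Let $\varepsilon_1,\dots,\varepsilon_n,\delta$ be orthogonal vectors with $(\varepsilon_i,\varepsilon_i)=\kappa$ and $(\delta,\delta)=1-\kappa$. Consider the following systems, where $p\geq2$ and $i\neq j$.
$$\begin{array}{l|c|l}
\text{type}&\kappa&\text{roots}\\ \hline
\mathfrak{sl}(n|1)&1/p&\varepsilon_i-\varepsilon_j,\ \pm(\varepsilon_i-\delta)\\
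\mathfrak{osp}(2|2n)&1/(2p)&\pm\varepsilon_i\pm\varepsilon_j,\ \pm2\varepsilon_i,\ \pm\varepsilon_i\pm\delta\\
\mathfrak{osp}(2n+1|2)&1/3&\pm\varepsilon_i\pm\varepsilon_j,\ \pm\varepsilon_i,\ \pm\varepsilon_i\pm\delta,\ \pm\delta
\end{array}$$
Let $\Pi$ be a system of simple roots of the superalgebra, and let $\h$ be its span. At the roots $\pm\varepsilon_i\pm\delta$, which have norm one, the rule (\ref{defm}) gives the odd reflections. At the other roots it gives the orthogonal reflections. So (iii) holds in all three families.

\smallskip
\noindent{\bf Example 3.} For the Gram matrix (\ref{ufo}), reflect successively at
$$\alpha_1,\quad2\alpha_1+\alpha_2,\quad\alpha_1+\alpha_2,\quad\alpha_1+2\alpha_2,\quad\alpha_2 .$$
The values of $m$ are $2,1,3,1,2$, and the last base is $-\Pi$. So (iii) holds. Here $a=-8(\alpha_1+\alpha_2)$, which gives the central charge $-126$ stated in the introduction.

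\end{document}
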